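\documentclass[a4paper, 10pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\av}[1]{\big\langle #1\big\rangle}

\title[Ancient solutions of the parabolic Lane--Emden system]{An optimal Liouville theorem for ancient solutions of the parabolic Lane--Emden system in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\allowdisplaybreaks

\begin{abstract}
Merle and Zaag [\textit{Comm. Pure Appl. Math.} \textbf{51} (1998) 139--196] proved that positive ancient solutions of type I of the subcritical equation $u_t-\Delta u=u^p$ do not depend on the space variable. For the system
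\[
u_t-\Delta u=v^p,\qquad v_t-\Delta v=u^q \qquad\text{in } \R^n\times(-\infty,0),
\]
the analogous statement was known only for $(p,q)$ in a small neighborhood of the diagonal. We prove it in the optimal range when $n\geqslant 48$, $p,q\geqslant1$ and $pq>1$: all positive ancient solutions are independent of $x$ if and only if $(p,q)$ lies below the critical hyperbola. Solutions of type I are classified on the hyperbola as well. As an application, we show that every subcritical blow-up in $\R^n$ has the rate and the constant of the ordinary differential system. The system is not variational in similarity variables. We compensate for this with a pointwise comparison of the two components and a convexity inequality for the linearized system.
\end{abstract}

\maketitle

\section{Introduction}

Liouville-type theorems are a basic tool in the study of singularities of superlinear parabolic problems. A theorem for solutions defined for all $t\in\R$ gives the order of magnitude of a singularity, see \cite{PQS07}. Its shape is governed by a stronger statement, namely the classification of \textit{ancient} solutions, which are defined only for $t<0$. For the equation $u_t-\Delta u=u^p$ with $p>1$ and $(n-2)p<n+2$ both are available. Giga and Kohn \cite{GK85} showed that bounded backward self-similar profiles are constant. Merle and Zaag \cite{MZ98} showed that positive ancient solutions obeying the self-similar bound are independent of $x$, and Quittner \cite{Qui21} removed that bound.

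This paper concerns the same classification for the parabolic Lane--Emden system
\begin{equation}\label{system}
\begin{cases}
u_t-\Delta u=v^p,\\
\,v_t-\Delta v=u^q,
\end{cases}
\end{equation}
where, throughout, $p,q\geqslant1$, $pq>1$, and solutions are classical. We set
\[
\alpha=\frac{2(p+1)}{pq-1},\qquad \beta=\frac{2(q+1)}{pq-1},\qquad d=\alpha+\beta+2.
\]
The pair $(p,q)$ lies below the critical hyperbola,
\begin{equation}\label{hyperbola}
\frac1{p+1}+\frac1{q+1}>1-\frac2n,
\end{equation}
exactly when $d>n$, and on it when $d=n$. The system has the spatially homogeneous solution
\[
\bar u(t)=\Gamma_1(-t)^{-\alpha/2},\qquad \bar v(t)=\Gamma_2(-t)^{-\beta/2},
\]
where $\Gamma_1,\Gamma_2>0$ are determined by $\alpha\Gamma_1=2\Gamma_2^p$ and $\beta\Gamma_2=2\Gamma_1^q$. An ancient solution is said to be of \textit{type I} if $u\leqslant C\bar u$ and $v\leqslant C\bar v$ in $\R^n\times(-\infty,0)$ for some $C$.

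The classification problem for \eqref{system} goes back to Andreucci, Herrero, and Vel\'azquez \cite{AHV97} and to Zaag \cite{Zaa01}. Their Liouville theorems are obtained by perturbation from the scalar equation, and hold for $(p,q)$ in a small neighborhood of a subcritical point of the diagonal $p=q$. For general exponents, particular blow-up solutions modeled on $(\bar u,\bar v)$ were constructed in \cite{GNZ18}.

Ng\^o, Nguyen, and Phan \cite[Theorem 1.5]{NNP17} proved, for $p\leqslant q$, that positive solutions in $\R^n\times\R$ satisfy
\begin{equation}\label{comparison}
\frac{u^{q+1}}{q+1}\leqslant\frac{v^{p+1}}{p+1}.
\end{equation}
This is the parabolic form of an inequality of Souplet \cite{Sou09}, and they proposed it as a step toward Liouville theorems for \eqref{system}. Recently Guo, Peng, Wang, and Yuan \cite{GPWY26}, building on the solution of the elliptic Lane--Emden conjecture in \cite{OAI26}, proved that there is no positive solution in $\R^n\times\R$ if \eqref{hyperbola} holds and $\min\{p,q\}\leqslant2$. This covers all subcritical exponents when $n\geqslant6$. It implies that positive ancient solutions are of type I, but does not identify them. Our main result identifies them in high dimensions.

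\begin{theorem}\label{thmMain}
Let $n\geqslant48$, $p,q\geqslant1$, and $pq>1$. If \eqref{hyperbola} holds, then every positive solution of \eqref{system} in $\R^n\times(-\infty,0)$ has the form
\begin{equation}\label{flat}
u(x,t)=\bar u(t-T),\qquad v(x,t)=\bar v(t-T)
\end{equation}
for some $T\geqslant0$. If \eqref{hyperbola} fails, there are positive ancient solutions which depend on $x$.
\end{theorem}

No bound or symmetry is assumed in Theorem~\ref{thmMain}. Its second assertion is classical, since positive stationary solutions exist on and above the hyperbola \cite{SZ98}. The first assertion is deduced from the following result, whose proof uses neither \cite{OAI26} nor the Liouville theorem of \cite{GPWY26}.

\begin{theorem}\label{thmTypeI}
Let $n\geqslant1$, $p,q\geqslant1$, $pq>1$, and $d\geqslant n$. Assume that
\begin{equation}\label{hypo}\tag{$\mathcal H$}
d\geqslant48,\qquad\text{or}\qquad d\geqslant16\ \text{ and }\ |\alpha-\beta|\leqslant1.
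\end{equation}
Then every positive ancient solution of \eqref{system} of type I has the form \eqref{flat}.
\end{theorem}

For $n\geqslant48$, Theorem~\ref{thmTypeI} applies to all $p,q\geqslant1$ with $pq>1$ on or below the hyperbola. Since $p,q\geqslant 1$ is equivalent to $|\alpha-\beta|\leqslant2$, it also reaches the hyperbola in half of the possible range of $\alpha-\beta$ as soon as $n\geqslant16$. Theorem~\ref{thmTypeI} has the following consequence for arbitrary solutions.

\begin{corollary}\label{corBlowup}
Assume \eqref{hyperbola} and \eqref{hypo}. For every $\varepsilon>0$ there is $\eta=\eta(n,p,q,\varepsilon)>0$ with the following property. If $(u,v)$ is a positive solution of \eqref{system} in $\Omega\times(0,T)$, where $\Omega\subset\R^n$ is any domain and $T<\infty$, and if $T-t\leqslant\eta\min\{t,\operatorname{dist}(x,\partial\Omega)^2\}$, then at $(x,t)$
\begin{equation}\label{uniform}
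\frac{\sqrt{T-t}\,|\nabla u|+(T-t)|\nabla^2u|}{\bar u(t-T)}+\frac{\sqrt{T-t}\,|\nabla v|+(T-t)|\nabla^2v|}{\bar v(t-T)}\leqslant\varepsilon .
\end{equation}
If moreover $\Omega=\R^n$ and $\|u(t)\|_\infty+\|v(t)\|_\infty$ is unbounded as $t\to T$, then
\begin{equation}\label{constant}
\lim_{t\to T}(T-t)^{\alpha/2}\|u(t)\|_\infty=\Gamma_1,\qquad \lim_{t\to T}(T-t)^{\beta/2}\|v(t)\|_\infty=\Gamma_2 .
\end{equation}
\end{corollary}

Let us describe the difficulty. The scalar theory rests on the monotone Gaussian energy of \cite{GK85}. For the system, the dissipation is a product of two different time derivatives and has no sign. In addition, when $\alpha\neq\beta$ the equations in similarity variables contain a non-variational term. This term is linear in the time derivative, so no dissipation can absorb it. It is absent from the unweighted energy used in \cite{GPWY26}.

We therefore treat the energy identity and a Pohozaev identity of Giga--Kohn type together. A suitable choice of multipliers produces a term which is nonnegative by \eqref{comparison}, and which controls the non-variational term through a Hardy inequality. To give a sign to products of derivatives we use the convexity of $(a,v)\mapsto a^2v^{1-p}$. The idea of correcting the energy by a convex function of $(u_t,v)$ is due to \cite{GPWY26}, whose correction is this function when $p=2$. Here we apply it to all first derivatives of $u$ at once. These estimates identify the limit of the rescaled solution as $t\to-\infty$. We then show by a maximum principle that $u$ and $v$ are convex in $x$, which replaces the center manifold analysis of \cite{MZ98,Zaa01}.

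We do not believe that the numbers $48$ and $16$ are significant. They come from the size of the Hardy constants, but our argument does not give the full subcritical range in lower dimensions. It also does not treat $\min\{p,q\}<1$, nor the case $n\leqslant5$, $\min\{p,q\}>2$ of the problem in $\R^n\times\R$, which remains open.

The paper has three further sections. Section 2 contains the integral estimates, Section 3 proves Theorem~\ref{thmTypeI}, and Section 4 proves Theorem~\ref{thmMain} and Corollary~\ref{corBlowup}.

\tableofcontents

\section{Integral estimates for the system (\ref{system}) in similarity variables}

In Sections 2 and 3 we assume the hypotheses of Theorem~\ref{thmTypeI}, and $(u,v)$ is a positive ancient solution of type I. By symmetry we take $p\leqslant q$, and we denote
\[
\delta=\beta-\alpha,\qquad \theta=\alpha+\beta=d-2,\qquad \sigma=\alpha/\beta,\qquad k=p-1 .
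\]
We have $p\beta=\alpha+2$, $q\alpha=\beta+2$, and $(p+1)\beta=(q+1)\alpha=d$. Hence $0\leqslant\delta\leqslant2$ and $k\beta=2-\delta$. By \eqref{hypo},
\[
\beta\geqslant7,\qquad 0\leqslant k\leqslant 2/7,\qquad 6/7\leqslant\sigma\leqslant1 .
\]
Let $y=x/\sqrt{-t}$, $s=-\log(-t)$, $U(y,s)=u/\bar u$, and $V(y,s)=v/\bar v$. With $\cL=-\Delta+\frac12y\cdot\nabla$, the bounded positive functions $U,V$ satisfy in $\R^n\times\R$
\begin{align}
U_s+\cL U+\frac\alpha2U&=\frac\alpha2V^p,\label{eqU}\\
V_s+\cL V+\frac\beta2V&=\frac\beta2U^q.\label{eqV}
\end{align}
The aim of this section is the following proposition.

\begin{proposition}\label{propKey}
We have
\begin{equation}\label{finite}
\int_{\R}\int_{\R^n}U_s^2\,e^{-|y|^2/4}\,dy\,ds<\infty .
\end{equation}
If $U$ and $V$ do not depend on $s$, then $U\equiv V\equiv1$.
\end{proposition}

We begin with pointwise information. The inequality \eqref{z} below is \eqref{comparison} in the new variables.

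\begin{lemma}\label{lemPointwise}
In $\R^n\times\R$ there holds
\begin{equation}\label{z}
z:=U/V^\sigma\leqslant1 .
\end{equation}
The first and second space derivatives of $U,V$ are bounded, while $U_s,V_s$ and their gradients are $O(1+|y|)$. Moreover,
\begin{equation}\label{degenerate}
|\nabla U|^2\leqslant CU,\qquad |\nabla V|^2\leqslant CV,\qquad |U_s|\leqslant C(1+|y|)U^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $l=\sigma^{-1/(q+1)}$, so that $\bar u=l\bar v^\sigma$. Since $\sigma\leqslant1$ and $\sigma(q+1)=p+1$,
\[
(\partial_t-\Delta)(u-lv^\sigma)\leqslant v^p\big(1-(u/(lv^\sigma))^q\big).
\]
Thus $(u-lv^\sigma)_+$ is subcaloric. It is at most $C\bar u$, which tends to $0$ as $t\to-\infty$, so it vanishes. This is \eqref{z}.

By scaling, it suffices to prove the derivative bounds at $t=-1$, with constants depending only on $n,p,q$ and the type I constant. We apply interior parabolic estimates to \eqref{system} and to its first derivatives. They show that in $\R^n\times[-2,-1/2]$ the functions $u,v$ are bounded in $C^{2,1}$, and that $u_t,v_t$ are Lipschitz in $x$ and $\frac12$-H\"older in $t$. Since
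\[
U_s=(-t)u_t/\bar u-\tfrac12y\cdot\nabla U-\tfrac\alpha2U,
\]
and similarly for $V$, the stated growth follows. The first two bounds in \eqref{degenerate} hold for any nonnegative function with bounded Hessian. Finally, for $0<h\leqslant1/2$ we have
\[
0\leqslant u(x,-1\pm h)\leqslant u(x,-1)\pm hu_t(x,-1)+Ch^{3/2}.
\]
Taking for $h$ a small multiple of $u(x,-1)^{2/3}$ gives $|u_t|\leqslant Cu^{1/3}$ at $t=-1$.
\end{proof}

It is convenient to work in the real dimension $d$. If $d>n$, we add a variable $\zeta>0$, on which $U$ and $V$ do not depend, and put
\[
Y=(y,\zeta),\qquad r=|Y|,\qquad d\mathfrak m=\zeta^{d-n-1}e^{-r^2/4}\,dy\,d\zeta .
\]
Gradients are then taken in $Y$, and $-\partial_\zeta^2-(d-n-1)\zeta^{-1}\partial_\zeta+\frac12\zeta\partial_\zeta$ is added to $\cL$. If $d=n$, we put $Y=y$ and $d\mathfrak m=e^{-r^2/4}dy$. In both cases, with $\kappa=d-r^2/2$,
\[
\int Y\cdot\nabla F\,d\mathfrak m=-\int\kappa F\,d\mathfrak m,\qquad \int F_1\,\cL F_2\,d\mathfrak m=\int\nabla F_1\cdot\nabla F_2\,d\mathfrak m
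\]
for the functions used below, and $\cL r^2=r^2-2d$, $\cL y_i=y_i/2$.

For $s_1<s_2$ we write
\[
\av{F}=\int_{s_1}^{s_2}\int F\,d\mathfrak m\,ds,
\]
and $O(1)$ stands for a quantity bounded independently of $s_1$ and $s_2$. In particular, $\av{F_s}=O(1)$ whenever $|F|$ is bounded by a polynomial in $r$. We shall use the quantities
\begin{align*}
D&=\av{U_sV_s}, & X&=\av{V_s\,y\cdot\nabla U+U_s\,y\cdot\nabla V},\\
Q&=\av{r^2\nabla U\cdot\nabla V}, & E&=\av{y\cdot(\beta V\nabla U-\alpha U\nabla V)},\\
J_0&=\av{VU_s},\quad J_2=\av{r^2VU_s}, & G&=\av{r^2V^{p+1}(1-z^{q+1})}.
\end{align*}
Note that $G=\av{r^2(V^{p+1}-U^{q+1})}$, and that $G\geqslant0$ by \eqref{z}.

\begin{lemma}\label{lemIdentities}
The following identities hold:
\begin{gather}
2D+\frac\delta2J_0=O(1),\label{energy}\\
Q+\frac\delta2E+dX+\delta\Big(dJ_0-\frac12J_2\Big)=O(1),\label{pohozaev}\\
E=\frac{\alpha\beta}4G-\frac\delta2Q-\frac\theta2J_2+O(1).\label{difference}
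\end{gather}
\end{lemma}

\begin{proof}
Multiply \eqref{eqU} by $V_s$ and \eqref{eqV} by $U_s$, and add. Since $\av{UV_s}=-J_0+O(1)$, we obtain \eqref{energy}.

Next, write $W_1=y\cdot\nabla U$ and $W_2=y\cdot\nabla V$. Multiply \eqref{eqV} by $W_1+\frac\alpha d\kappa U$ and \eqref{eqU} by $W_2+\frac\beta d\kappa V$, and add. The right-hand sides integrate to zero, because $\alpha/d=1/(q+1)$ and $\beta/d=1/(p+1)$. The time derivatives contribute $X+\frac\delta d\av{\kappa VU_s}+O(1)$. The terms with $\cL$ contribute
\[
\av{(2-\kappa)\nabla U\cdot\nabla V}+\frac\theta d\av{\kappa\nabla U\cdot\nabla V}-\frac1d\av{\alpha UW_2+\beta VW_1}
=\frac1dQ-\frac1d\av{\alpha UW_2+\beta VW_1}.
\]
Since $\av{\kappa UV}=-\av{VW_1+UW_2}$, the terms of order zero contribute
\[
\beta\Big(\frac12-\frac\alpha d\Big)\av{VW_1}+\alpha\Big(\frac12-\frac\beta d\Big)\av{UW_2}.
\]
The total coefficients of $\av{VW_1}$ and $\av{UW_2}$ are $\beta\delta/(2d)$ and $-\alpha\delta/(2d)$. Multiplying by $d$ gives \eqref{pohozaev}.

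Finally, multiplying \eqref{eqU} by $r^2V$ and \eqref{eqV} by $r^2U$, we get
\begin{align*}
J_2+Q+2\av{VW_1}+\frac\alpha2\av{r^2UV}&=\frac\alpha2\av{r^2V^{p+1}},\\
-J_2+Q+2\av{UW_2}+\frac\beta2\av{r^2UV}&=\frac\beta2\av{r^2U^{q+1}}+O(1).
\end{align*}
Subtracting $\alpha$ times the second line from $\beta$ times the first gives \eqref{difference}.
\end{proof}

If \eqref{difference} is inserted in \eqref{pohozaev}, then $G$ appears with the favorable sign and $Q$ has the coefficient $1-\delta^2/4$. This coefficient degenerates as $p\to1$, so we need a second estimate for $E$. From now on we write $f=\nabla V/V$.

\begin{lemma}\label{lemE}
If $d\geqslant48$, then $E\geqslant-\frac12Q+O(1)$.
\end{lemma}

\begin{proof}
Denote
\[
\varepsilon=1-\sigma=\frac\delta\beta\leqslant\frac4d\leqslant\frac1{12},\qquad w=V^\sigma-U,\qquad \omega=1-z\in[0,1),\qquad \xi=\frac{\nabla w}{V^\sigma},
\]
and consider the auxiliary function
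\[
\Phi=Vw+V^\varepsilon w^2=V^{1+\sigma}\omega(1+\omega).
\]
By \eqref{degenerate}, the functions $V^{1+\sigma}|f|^2$ and $V^{1+\sigma}|\xi|^2$ are bounded. From \eqref{eqU} and \eqref{eqV},
\[
w_s+\cL w+\frac\alpha2w=-\frac\alpha2V^p(1-z^q)+\sigma\varepsilon V^\sigma|f|^2 .
\]
Regarding $\Phi$ as a function of $(w,V)$, we deduce that
\[
\Phi_s+\cL\Phi+\frac\theta2\Phi=-V^{p+1}N_1-V^{1+\sigma}N_2,
\]
where
\begin{align*}
N_1&=\frac\alpha2(1+2\omega)(1-z^q)-\frac\beta2z^q\omega(1+\varepsilon\omega),\\
N_2&=2|\xi|^2+(2+4\varepsilon\omega)\,\xi\cdot f-\sigma\varepsilon(1+\omega)^2|f|^2 .
\end{align*}
We have $N_1\geqslant0$, because $1-z^q\geqslant qz^q\omega$ and $q\alpha>\beta$. Testing with $r^2$ therefore gives
\begin{equation}\label{Phi}
\frac d2\av{r^2\Phi}\leqslant2d\av{\Phi}-\av{r^2V^{1+\sigma}N_2}+O(1).
\end{equation}

On the other hand, $\beta V\nabla U-\alpha U\nabla V=\alpha w\nabla V-\beta V\nabla w$, whence
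\[
\beta V\nabla U-\alpha U\nabla V+\beta\nabla\Phi=2\beta V^{1+\sigma}\omega\,(\xi+jf),\qquad j:=1-\frac{\varepsilon(1-\omega)}2\in\Big[\frac{23}{24},1\Big].
\]
Thus $E=\beta\av{\kappa\Phi}+2\beta\av{V^{1+\sigma}\omega\,y\cdot(\xi+jf)}$. By \eqref{Phi} and Young's inequality,
\begin{align*}
E&\geqslant\beta\av{V^{1+\sigma}\omega\big(\theta(1+\omega)+2y\cdot(\xi+jf)\big)}+\frac\beta d\av{r^2V^{1+\sigma}N_2}+O(1)\\
&\geqslant\Big\langle r^2V^{1+\sigma}\Big(\frac\beta dN_2-\rho\,|\xi+jf|^2\Big)\Big\rangle+O(1),\qquad \rho:=\frac{\beta\omega}{\theta(1+\omega)}.
\end{align*}
Since $\nabla U\cdot\nabla V=V^{1+\sigma}(\sigma f-\xi)\cdot f$, we arrive at
\[
E+\frac12Q\geqslant\av{r^2V^{1+\sigma}\big(I_1|\xi|^2+I_2\,\xi\cdot f+I_3|f|^2\big)}+O(1),
\]
with
\[
I_1=\frac{2\beta}d-\rho,\qquad I_2=\frac\beta d(2+4\varepsilon\omega)-2\rho j-\frac12,\qquad I_3=\frac\sigma2-\frac\beta d\sigma\varepsilon(1+\omega)^2-\rho j^2 .
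\]
Let $\vartheta=2\omega/(1+\omega)\in[0,1]$. Then $\omega\leqslant\vartheta$, and $(1+\omega)^2=4(2-\vartheta)^{-2}\leqslant1+3\vartheta$ by convexity. For $d\geqslant48$ we also have
\[
\frac{23}{48}\leqslant\frac\beta d\leqslant\frac12,\qquad \frac\vartheta4\leqslant\rho\leqslant\frac{6\vartheta}{23},\qquad \sigma\geqslant\frac{11}{12},\qquad \sigma\varepsilon\leqslant\frac{11}{144}.
\]
It follows that
\begin{gather*}
I_1\geqslant\frac23,\qquad -\frac3{16}\leqslant I_2\leqslant\frac12+\frac\vartheta6-\frac{23\vartheta}{48}=\frac12-\frac{5\vartheta}{16},\\
I_3\geqslant\frac{11}{24}-\frac{11}{288}(1+3\vartheta)-\frac{6\vartheta}{23}\geqslant\frac5{12}-\frac{3\vartheta}8 .
\end{gather*}
The inequality $(\frac12-\frac{5\vartheta}{16})^2\leqslant\frac83(\frac5{12}-\frac{3\vartheta}8)$ holds at $\vartheta=0$ and at $\vartheta=1$, hence on $[0,1]$ by convexity. So $I_2^2\leqslant4I_1I_3$, and the lemma follows.
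\end{proof}

The integrands of $D$ and $Q$ have no sign. The next lemma shows that the integrals nevertheless behave like squares. We set
\[
P=\frac{\alpha p}2V^{k},\qquad \phi_0=\frac{U_s}{\sqrt P},\qquad \phi=(\phi_1,\dots,\phi_n)=\frac{\nabla U}{\sqrt P},
\]
and
\[
c=\frac{2(1-k)}{2-k}\in\Big[\frac56,1\Big],\qquad \gamma=\frac{d-2}{\sqrt{d(d-4)}}\geqslant1,\qquad H=\frac{(d-2)^2}4 .
\]

\begin{lemma}\label{lemPositive}
There are finite quantities $\cD\geqslant\frac{d-4}4\av{\phi_0^2}$ and $\cQ\geqslant\frac d4\av{r^2|\phi|^2}$ such that
\begin{equation}\label{positive}
D=\cD+O(1),\qquad Q\geqslant\Big(1-\frac4{cd}\Big)\cQ+O(1),\qquad |X|\leqslant2\gamma\sqrt{\cD\cQ}+O(1),
\end{equation}
and
\begin{equation}\label{hardy}
\Big\langle\Big(\frac H{r^2}+\frac{r^2}{16}\Big)\phi_0^2\Big\rangle\leqslant\frac d{c(d-4)}\,\cD .
\end{equation}
\end{lemma}

\begin{proof}
Let $(a_0,b_0)=(U_s,V_s)$ and $(a_i,b_i)=(\partial_iU,\partial_iV)$ for $1\leqslant i\leqslant n$. Differentiating \eqref{eqU}, we get
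\[
(\partial_s+\cL+\alpha_i)a_i=Pb_i,\qquad \alpha_0=\frac\alpha2,\qquad \alpha_i=\frac{\alpha+1}2\quad(i\geqslant1),
\]
while \eqref{eqV} gives
\[
(\partial_s+\cL)\frac1P=\frac1P\Big(\frac{k\beta}2-\frac{k\beta}2\frac{U^q}V-k(k+1)|f|^2\Big).
\]
By the product rule, for $0\leqslant i,j\leqslant n$,
\begin{equation}\label{matrix}
\Big(\partial_s+\cL+\alpha_i+\alpha_j-\frac{k\beta}2\Big)(\phi_i\phi_j)=a_ib_j+a_jb_i-2M_{ij},
\end{equation}
where
\[
M_{ij}=\Big(\nabla\phi_i-\frac k2\phi_if\Big)\cdot\Big(\nabla\phi_j-\frac k2\phi_jf\Big)+\Big(\frac{k(1-k)}2|f|^2+\frac{k\beta}4\frac{U^q}V\Big)\phi_i\phi_j .
\]
The matrix $(M_{ij})$ is nonnegative definite, and
\begin{equation}\label{Mii}
M_{ii}\geqslant|\nabla\phi_i|^2-k\phi_if\cdot\nabla\phi_i+\frac{k(2-k)}4\phi_i^2|f|^2\geqslant c|\nabla\phi_i|^2 .
\end{equation}
The constant $\alpha_i+\alpha_j-k\beta/2$ equals $(d-4)/2$, $(d-3)/2$, or $(d-2)/2$, according as two, one, or none of the indices are zero.

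Since $k\leqslant2\sigma/3$, Lemma~\ref{lemPointwise} shows that $|\phi_i|\leqslant C(1+|y|)$. Test \eqref{matrix}, for $i=j$, with $(1+r^2)$ times a cut-off function, and move $\cL$ onto the test function. By monotone convergence, $\av{(1+r^2)M_{ii}}<\infty$. We may therefore test \eqref{matrix} with $1$, $r^2$, and $y_i$. Writing $M'=\sum_{i\geqslant1}M_{ii}$ and
\[
\cD=\av{M_{00}}+\frac{d-4}4\av{\phi_0^2},\qquad \cQ=\av{r^2M'}+\frac d4\av{r^2|\phi|^2},
\]
we obtain
\begin{gather*}
D=\cD+O(1),\qquad Q=\cQ-d\av{|\phi|^2}+O(1),\\
X=2\sum_{i\geqslant1}\av{y_iM_{0i}}+\frac{d-2}2\av{\phi_0\,y\cdot\phi}+O(1).
\end{gather*}
As $|\sum_iy_iM_{0i}|^2\leqslant r^2M_{00}M'$, the bound for $X$ follows from the Cauchy--Schwarz inequality.

We now use two Hardy inequalities. Expanding the nonnegative quantities
\[
\Big\langle\Big|r\nabla\psi+\frac d2\frac Yr\psi\Big|^2\Big\rangle\qquad\text{and}\qquad\Big\langle\Big|\nabla\psi+\Big(\frac{d-2}{2r^2}-\frac14\Big)Y\psi\Big|^2\Big\rangle
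\]
and integrating the mixed terms by parts, we find
\[
\av{r^2|\nabla\psi|^2}\geqslant\frac d4\av{(d-r^2)\psi^2},\qquad
\av{|\nabla\psi|^2}\geqslant\Big\langle\Big(\frac H{r^2}+\frac{r^2}{16}-\frac d4\Big)\psi^2\Big\rangle .
\]
The first one, together with \eqref{Mii} and $c\leqslant1$, gives $\cQ\geqslant\frac{cd^2}4\av{|\phi|^2}$, and hence the bound for $Q$. The second one shows that $c$ times the left-hand side of \eqref{hardy} is at most $\av{M_{00}}+\frac d4\av{\phi_0^2}\leqslant\frac d{d-4}\cD$.
\end{proof}

We can now combine these estimates.

\begin{proof}[Proof of Proposition~\ref{propKey}]
Let $\nu=1$ if $\delta\leqslant1$, and $\nu=1/2$ if $\delta>1$. In the second case $d\geqslant48$ by \eqref{hypo}. In \eqref{pohozaev} we split $E=\nu E+(1-\nu)E$, and we apply \eqref{difference} to the first part and Lemma~\ref{lemE} to the second. This gives
\begin{equation}\label{mixed}
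\mu Q+\frac{\nu\delta\alpha\beta}8G+dX+\delta(dJ_0-\lambda J_2)\leqslant O(1),
\end{equation}
where
\[
\mu=1-\frac{\nu\delta^2}4-\frac{(1-\nu)\delta}4\geqslant\frac14,\qquad \lambda=\frac{2+\nu\theta}4\leqslant\frac d4 .
\]
We denote
\[
\mu'=\mu\Big(1-\frac4{cd}\Big)\in(0,1),\qquad K=4d+\frac{d^2\gamma^2}{\mu'},\qquad m=\frac K2 .
\]
By \eqref{positive}, we have $\mu Q+dX\geqslant-(d^2\gamma^2/\mu')\cD+O(1)$. Adding $2(m-d)$ times \eqref{energy} to \eqref{mixed}, and noting that $4(m-d)-d^2\gamma^2/\mu'=K$, we obtain
\begin{equation}\label{almost}
K\cD+\frac{\nu\delta\alpha\beta}8G\leqslant\delta\,|mJ_0-\lambda J_2|+O(1).
\end{equation}

It remains to estimate the non-variational term on the right. Since $U^{1/\sigma}U_s$ is an exact derivative in $s$,
\[
mJ_0-\lambda J_2=\av{(m-\lambda r^2)\,\phi_0\,\sqrt P\,(V-U^{1/\sigma})}+O(1).
\]
By \eqref{z} and $1/\sigma\leqslant q+1$,
\[
\av{r^2P(V-U^{1/\sigma})^2}=\frac{\alpha p}2\av{r^2V^{p+1}(1-z^{1/\sigma})^2}\leqslant\frac{\alpha p}2G .
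\]
Since $m\geqslant d^2/2\geqslant2\lambda(d-2)$, we also have
\[
\frac{(m-\lambda r^2)^2}{r^2}\leqslant\frac{m^2}{r^2}+\lambda^2r^2\leqslant\frac{m^2}H\Big(\frac H{r^2}+\frac{r^2}{16}\Big).
\]
The Cauchy--Schwarz inequality, \eqref{hardy}, and Young's inequality now yield
\begin{align*}
\delta\,|mJ_0-\lambda J_2|&\leqslant\delta m\Big(\frac{2\alpha pd}{c(d-4)(d-2)^2}\,\cD\,G\Big)^{1/2}+O(1)\\
&\leqslant\frac{\nu\delta\alpha\beta}8G+\Lambda K\cD+O(1),
\end{align*}
where
\[
\Lambda=\frac{\delta pdK}{\nu\beta c(d-4)(d-2)^2}=\frac1{\nu\beta}\,\frac{\delta p}c\Big(\frac{d^2}{(d-4)^2\mu'}+\frac{4d^2}{(d-4)(d-2)^2}\Big).
\]
We claim that $\Lambda<1$. The functions $d^2/(d-4)^2$ and $d^2/((d-4)(d-2)^2)$ decrease in $d$, and there are two cases.

\medskip\noindent\textbf{Case 1}. \textit{Suppose that $\delta\leqslant1$ and $d\geqslant16$.} Then $\nu\beta\geqslant7$, $p\leqslant9/7$, $c\geqslant5/6$, and $\mu'\geqslant\frac34\cdot\frac7{10}$. Hence
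\[
\Lambda\leqslant\tfrac17\cdot1.55\cdot(3.39+0.44)<1 .
\]

\medskip\noindent\textbf{Case 2}. \textit{Suppose that $\delta>1$ and $d\geqslant48$.} Then $\beta\geqslant23.5$, $k<1/23$, and $c\geqslant1-k$. Thus $cd\geqslant45$ and $\mu'\geqslant\frac14\cdot\frac{41}{45}$. Moreover,
\[
\frac{\delta p}c\leqslant\delta(1+3k)=\delta+(2-\delta)\frac{3\delta}\beta\leqslant2 .
\]
Hence
\[
\Lambda\leqslant\tfrac1{11.75}\cdot2\cdot(5.23+0.1)<1 .
\]

\medskip
The claim is proved, and \eqref{almost} gives $\cD=O(1)$. Since $P$ is bounded, \eqref{finite} follows.

Finally, suppose that $U$ and $V$ do not depend on $s$. Then $X=J_0=J_2=0$, and \eqref{mixed} and \eqref{positive} give $\cQ=O(1)$. But $\av{r^2|\phi|^2}$ is a constant multiple of $s_2-s_1$, so $\nabla U\equiv0$. By \eqref{eqU} and \eqref{eqV}, the function $V$ is constant too, with $U=V^p$ and $V=U^q$. As $pq>1$, we get $U\equiv V\equiv1$.
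\end{proof}

\section{Ancient solutions of type I: Proof of Theorem~\ref{thmTypeI}}

In this section the auxiliary variable $\zeta$ is no longer used. We need the following maximum principle, in which the drift in $\cL$ compensates for a potential of the wrong sign at large $|y|$.

\begin{lemma}\label{lemMax}
For every $M\geqslant1$ there is $R=R(n,M)$ with the following property. Let $h=-1$ for $|y|\leqslant R$ and $h=M$ for $|y|>R$. If $\chi\geqslant0$ is bounded and locally Lipschitz, and
\[
\chi_s+\cL\chi\leqslant h\chi\qquad\text{in }\R^n\times(-\infty,s_0)
\]
in the sense of distributions, then $\chi\equiv0$.
\end{lemma}

\begin{proof}
Let $b=(1+|y|^2/R^2)^N$, where $N=2M+2$ and $R^2=4N(n+2N)$. Then $\Delta b\leqslant b/2$ everywhere, $y\cdot\nabla b\geqslant0$ everywhere, and $\frac12y\cdot\nabla b\geqslant(M+1)b$ for $|y|\geqslant R$. Hence $\cL b-hb\geqslant b/2$. Since $b\to\infty$ as $|y|\to\infty$, the comparison principle in large balls gives
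\[
\chi(y,s)\leqslant\|\chi\|_\infty\,e^{-(s-s_1)/2}\,b(y)\qquad\text{for }s_1<s<s_0 .
\]
We conclude by letting $s_1\to-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmTypeI} completed]
Let $s_j\to-\infty$. By Schauder estimates, a subsequence of $(U,V)(\cdot,\cdot+s_j)$ converges in $C^{2,1}_{\rm loc}(\R^n\times\R)$ to a bounded nonnegative solution of \eqref{eqU}--\eqref{eqV}. By \eqref{finite}, its first component does not depend on $s$. By \eqref{eqU}, neither does the second. By the strong maximum principle, the limit is either $(0,0)$ or positive. In the latter case it corresponds to a positive ancient solution of type I, so it equals $(1,1)$ by Proposition~\ref{propKey}.

The continuous function $V(0,s)$ thus has no limit points other than $0$ and $1$ as $s\to-\infty$, and therefore converges. This leaves two cases, in each of which the convergence takes place in $C^{2,1}_{\rm loc}$.

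\medskip\noindent\textbf{Case 1}. \textit{Suppose that $(U,V)\to(0,0)$ as $s\to-\infty$.} By \eqref{z} and $\sigma q=1+2/\beta$,
\[
V_s+\cL V\leqslant\frac\beta2\big(V^{2/\beta}-1\big)V .
\]
The coefficient on the right is bounded above by some $M\geqslant1$. As $\beta\geqslant7$, it is at most $-1$ for $|y|\leqslant R(n,M)$ and $s\leqslant s_0$, provided that $-s_0$ is large. Lemma~\ref{lemMax} gives $V=0$ for $s<s_0$, which contradicts positivity.

\medskip\noindent\textbf{Case 2}. \textit{Suppose that $(U,V)\to(1,1)$ as $s\to-\infty$.} Being positive, $u$ and $v$ are smooth. Fix a unit vector $e\in\R^n$ and $\eta>0$, and set
\[
g_1=\partial_e^2u+\eta u_t,\qquad g_2=\partial_e^2v+\eta v_t .
\]
Since $p,q\geqslant1$, the nonlinearities are convex, and differentiating \eqref{system} gives
\[
(\partial_t-\Delta)g_1\geqslant pv^{p-1}g_2,\qquad (\partial_t-\Delta)g_2\geqslant qu^{q-1}g_1 .
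\]
The rescaled functions $G_1=(-t)g_1/\bar u$ and $G_2=(-t)g_2/\bar v$ are bounded, by the proof of Lemma~\ref{lemPointwise}. They satisfy
\[
\Big(\partial_s+\cL+\frac\alpha2+1\Big)G_1\geqslant\frac{\alpha p}2V^{p-1}G_2,\qquad
\Big(\partial_s+\cL+\frac\beta2+1\Big)G_2\geqslant\frac{\beta q}2U^{q-1}G_1 .
\]
By Kato's inequality, the sum of the negative parts $\chi=(G_1)_-+(G_2)_-$ satisfies
\begin{equation}\label{chi}
\chi_s+\cL\chi\leqslant M\chi\qquad\text{in }\R^n\times\R
\end{equation}
for some $M\geqslant1$. As $s\to-\infty$, locally uniformly in $y$,
\[
G_1=\partial_e^2U+\eta\Big(U_s+\frac12y\cdot\nabla U+\frac\alpha2U\Big)\to\frac{\eta\alpha}2>0,
\]
and likewise $G_2\to\eta\beta/2$. Hence, for some $s_0$, we have $\chi=0$ when $|y|\leqslant R(n,M)+1$ and $s\leqslant s_0$. Lemma~\ref{lemMax} shows that $\chi=0$ for $s<s_0$. By \eqref{chi} and the maximum principle for bounded subsolutions, $\chi=0$ for all $s$.

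Letting $\eta\to0$, we obtain $\partial_e^2u\geqslant0$ and $\partial_e^2v\geqslant0$ for every $e$. Thus $u(\cdot,t)$ and $v(\cdot,t)$ are convex and bounded on $\R^n$, and therefore constant. Now $u'=v^p$ and $v'=u^q$, so
\[
\frac{v^{p+1}}{p+1}-\frac{u^{q+1}}{q+1}
\]
is constant in time. It vanishes, because $u,v\to0$ as $t\to-\infty$. Integrating the resulting equation for $v$ gives \eqref{flat}, with $T\geqslant0$ since the solution exists for all $t<0$.
\end{proof}

\section{Arbitrary solutions and blow-up: Proofs of Theorem~\ref{thmMain} and Corollary~\ref{corBlowup}}

We use the following universal estimate, which is \cite[Corollary 1.2(i)]{GPWY26}. Assume \eqref{hyperbola}, $pq>1$, and $\min\{p,q\}\leqslant2$. Let $\Omega\subset\R^n$ be a domain and $-\infty\leqslant T_0<T\leqslant\infty$. Then every positive solution of \eqref{system} in $\Omega\times(T_0,T)$ satisfies
\begin{equation}\label{universal}
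u^{1/\alpha}+v^{1/\beta}\leqslant C(n,p,q)\Big((t-T_0)^{-1/2}+(T-t)^{-1/2}+\operatorname{dist}(x,\partial\Omega)^{-1}\Big),
\end{equation}
where terms involving an infinite distance are zero. Under \eqref{hypo} we have $\min\{p,q\}\leqslant9/7$, so \eqref{universal} is available.

\begin{proof}[Proof of Theorem~\ref{thmMain}]
If \eqref{hyperbola} holds, then $d>n\geqslant48$, so \eqref{hypo} holds. By \eqref{universal} with $\Omega=\R^n$, $T_0=-\infty$, and $T=0$, every positive ancient solution is of type I, and Theorem~\ref{thmTypeI} applies. If \eqref{hyperbola} fails, the positive radial stationary solutions of \cite{SZ98} are ancient solutions, and they are not constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corBlowup}]
We assume $p\leqslant q$ and put $U=u/\bar u(t-T)$ and $V=v/\bar v(t-T)$. Along with \eqref{uniform}, we shall prove that at the same points
\begin{equation}\label{extra}
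U\leqslant1+\varepsilon,\qquad V\leqslant1+\varepsilon,\qquad |U-V^\sigma|\leqslant\varepsilon .
\end{equation}
Suppose that no $\eta$ works. Then there are solutions $(u_j,v_j)$ in $\Omega_j\times(0,T_j)$ and points $(x_j,t_j)$ at which one of these inequalities fails, while $\lambda_j=\sqrt{T_j-t_j}$ satisfies
\[
\lambda_j^2\leqslant j^{-1}\min\{t_j,\operatorname{dist}(x_j,\partial\Omega_j)^2\}.
\]
By \eqref{universal} and Schauder estimates, a subsequence of
\[
\big(\lambda_j^\alpha u_j,\lambda_j^\beta v_j\big)(x_j+\lambda_jx,\,T_j+\lambda_j^2t)
\]
converges in $C^{2,1}_{\rm loc}(\R^n\times(-\infty,0))$ to a nonnegative ancient solution of type I. If one component of the limit vanishes at some point, then both vanish at all earlier times by the strong maximum principle, and at all later times by uniqueness. Otherwise the limit has the form \eqref{flat}, by Theorem~\ref{thmTypeI}.

In either case the limit is independent of $x$, and its quotients by $\bar u$ and $\bar v$ satisfy $U=V^\sigma\leqslant1$. Evaluating at $(0,-1)$ gives a contradiction. This proves \eqref{uniform} and \eqref{extra}.

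Now let $\Omega=\R^n$, and suppose that the solution is unbounded as $t\to T$. By \eqref{universal}, it is bounded on compact time intervals in $(0,T)$. Suppose that $\|U(t)\|_\infty<1$ and $\|V(t)\|_\infty<1$ at some time $t$. Then at that time $(u,v)$ lies below $(\bar u,\bar v)(t-T')$ for some $T'>T$, and by comparison it stays bounded up to time $T$. This is impossible, so
\[
\max\{\|U(t)\|_\infty,\|V(t)\|_\infty\}\geqslant1\qquad\text{for all }t\in(0,T).
\]
Together with \eqref{extra}, this shows that both norms tend to $1$ as $t\to T$, which is \eqref{constant}.
\end{proof}

\end{document}
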